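\documentclass[12pt,leqno,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\mR}{\mathbb{R}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\vt}{\vartheta}

\begin{document}

\title{One far field pattern determines a penetrable polyhedron}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a penetrable polyhedron in $\mR^n$, $n\ge2$, convex or not, and its real constant potential are determined by the far field pattern of any one incident wave at any one energy. Earlier results recover the convex hull. The same conclusion holds for piecewise constant potentials on unknown polyhedral partitions, under an explicit generic condition at the edges. We also recover real analytic potentials in unknown polygons and, for $n\ge3$, in unknown polyhedra without right dihedral angles.
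\end{abstract}

\maketitle

\section{Introduction}

\subsection{Background}

The subject of this paper is \emph{inverse scattering with a single measurement}. One incident wave of fixed energy is sent towards a scatterer, and one asks whether the resulting far field pattern identifies the scatterer.

For sound-soft polyhedra the answer is positive and convexity plays no role \cite{CY,AR,LZ}. The proofs use reflection principles, which are not available for penetrable scatterers. For these some geometric hypothesis is necessary, since a radial medium can be invisible to a suitable incident wave \cite{CM}.

Progress on penetrable scatterers came from corner scattering. Bl{\aa}sten, P\"aiv\"arinta and Sylvester \cite{BPS} showed that rectangular corners scatter every incident wave, and P\"aiv\"arinta, Salo and Vesalainen \cite{PSV} treated all convex corners in the plane. See \cite{CV,SS} for later developments. Elschner and Hu \cite{EH1,EH2} and Hu, Salo and Vesalainen \cite{HSV} used corner scattering to determine the shape of a \emph{convex} polygon or polyhedron from one far field pattern. These arguments need a corner of one scatterer near which the other total wave is analytic. As pointed out in \cite[Section 3]{EH2}, for a nonconvex polyhedron they give the convex hull. The recent work of Ruff and Xiao \cite{RX} allows two materials to meet at a planar corner, and again recovers the convex hull.

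The values of the potential were studied by Bl{\aa}sten and Liu \cite{BL}. For $n=2,3$ they recover a piecewise constant potential when its cells are known in advance, or when its interfaces are convex and nested. They assume that the total wave is nonzero at the vertices, which is guaranteed for plane waves of low frequency. They conjecture that one or a few plane waves suffice for more general media, such as piecewise polynomial ones.

For real potentials we remove the convexity, the knowledge of the cells and the assumption on the total wave, and we also treat piecewise analytic values.

\subsection{Polyhedral potentials}

Fix $n\ge2$ and $\lambda>0$. An \emph{incident wave} is any nonzero solution $u_0$ of $(-\Delta-\lambda)u_0=0$ in $\mR^n$, for instance a plane wave. Let $V\in L^\infty(\mR^n)$ be real and compactly supported. There is a unique \emph{total wave} $u\in H^2_{\rm loc}(\mR^n)$ such that
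\[
(-\Delta+V-\lambda)u=0
\]
and $u-u_0$ satisfies the Sommerfeld radiation condition. Its \emph{far field pattern} $u^\infty$ is defined by
\[
(u-u_0)(R\omega)=R^{-\frac{n-1}2}e^{i\sqrt\lambda R}\bigl(u^\infty(\omega)+o(1)\bigr),\qquad \omega\in S^{n-1},\ R\to\infty.
\]

We call $V$ \emph{polyhedral} if there is a finite family of hyperplanes such that, on each component $P$ of the complement of their union, $V$ agrees with a function that is real analytic near $\overline P$. If these functions are constants, $V$ is \emph{piecewise constant}.

Let $E$ be an affine subspace of codimension two and let $z\in E$. Take orthonormal coordinates $(x,y)\in\mR^2\times\mR^{n-2}$ with $E=\{x=0\}$, and write $x=re^{i\theta}$. If $n=2$, the variable $y$ is absent and all terms containing $y$-derivatives are zero. We call $(z,E)$ an \emph{edge} of $V$ if finitely many half-hyperplanes $\theta=\text{const}$ divide a neighbourhood of $z$ into wedges, in each of which $V$ agrees with a function analytic near $z$. The step function $\theta\mapsto\lim_{r\to0}V(re^{i\theta},y)$ is the \emph{profile} of the edge. For functions on the circle we write
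\[
\hat f(m)=\int_0^{2\pi}f(\theta)e^{im\theta}\,d\theta .
\]

\begin{definition}
A real step function $f$ on the circle is \emph{balanced} if $f(\theta)+f(\theta+\pi)$ is constant. It is \emph{nondegenerate} if
\begin{equation}\label{nondeg}
\hat f(2)\ne0\quad\text{and}\quad|\hat f(2m)|\ne|\hat f(2)|\ \text{ for all }m\ge2.
\end{equation}
A piecewise constant potential is \emph{admissible} if each of its profiles is balanced or nondegenerate.
\end{definition}

Since $\hat f(m)\to0$, only finitely many of the inequalities \eqref{nondeg} need to be checked for a given $f$.

\subsection{Main results}

By a \emph{polyhedron} we mean a nonempty bounded open set whose boundary is Lipschitz and is contained in finitely many hyperplanes. It may have several components, and it may have cavities. In the following theorems, the energy $\lambda$ and the incident wave $u_0$ are fixed but arbitrary.

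\begin{thm}\label{thm1}
Let $D,\tilde D\subset\mR^n$ be polyhedra and let $c,\tilde c\in\mR\setminus\{0\}$. If $c\chi_D$ and $\tilde c\chi_{\tilde D}$ produce the same far field pattern, then $D=\tilde D$ and $c=\tilde c$.
\end{thm}

This is a special case of the next result, in which any number of materials may meet at an edge. The two partitions need not be related.

\begin{thm}\label{thm2}
If two admissible piecewise constant potentials $V,\tilde V$ in $\mR^n$ produce the same far field pattern, then $V=\tilde V$.
\end{thm}

\begin{remark}
By Lemma \ref{lem_adm}, admissibility is automatic if the discontinuities at each edge lie in at most two hyperplanes. This covers all real linear combinations of characteristic functions of polyhedra with disjoint boundaries, and all real pixel and voxel arrays, whose grids may be unknown. On an arbitrary partition into convex polytopes, almost every choice of values is admissible.
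\end{remark}

We say that a polyhedral potential has \emph{simple edges} if every edge can be described by two wedges, of angles $L\le\pi$ and $2\pi-L$, in such a way that for $L<\pi$ the jump of the profile does not vanish identically in $y$. An example is $\sum_k\varphi_k\chi_{D_k}$, where the polyhedra $D_k$ have disjoint boundaries, and $\varphi_k$ is real analytic near $\overline{D_k}$ and does not vanish identically on any $(n-2)$-dimensional face of $D_k$.

\begin{thm}\label{thm3}
Let $V,\tilde V$ be polyhedral potentials with simple edges. If $n\ge3$, assume that none of the angles $L$ equals $\pi/2$. If $V$ and $\tilde V$ produce the same far field pattern, then $V=\tilde V$.
\end{thm}

Taking $\lambda=k^2$ and $V=-k^2m$ gives the same statements for acoustic scattering by a real contrast $m$ at any wavenumber $k>0$. By analyticity, it is enough to know the far field pattern on a nonempty open subset of $S^{n-1}$.

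\subsection{Structure of argument}

Suppose that $V\ne\tilde V$ have the same far field pattern. In Section \ref{sec_edge} we find an edge near which both the potentials and the total waves agree outside a wedge of angle less than $\pi$.

The method of \cite{BPS,PSV} extracts from such a situation the vanishing of a Laplace transform over a sector, in which the leading harmonic polynomial of the wave appears. In \cite[Section 5]{PSV} this is evaluated in circular harmonics. For a sector of angle $L$ and a polynomial of degree $M\ge1$, it becomes a linear system with the invertible matrix
\begin{equation}\label{psv}
\begin{pmatrix}1&\xi_M\\ \xi_M&1\end{pmatrix},\qquad \xi_M=\frac{\sin((M+1)L)}{(M+1)\sin L}.
\end{equation}
In our problem the sector is replaced by $V-\tilde V$, and the corresponding matrix can be zero. This happens for even $M$ when two sectors have a common bisector and supplementary angles, a configuration that also appears as an obstruction for sources in \cite{RX}.

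We use the matrix \eqref{psv} in a different way. The total wave has an expansion in powers of $r$ and $\log r$, of the kind that goes back to Kondrat'ev \cite{K} and whose first terms were used in \cite{EH2}. In Section \ref{sec_log} we observe that, up to a factor, \eqref{psv} maps the coefficient of $r^M(\log r)^j$ to that of $r^{M+2}(\log r)^{j+1}$ along the top logarithmic terms. Its invertibility therefore produces infinitely many nonzero terms. Differentiating the expansion with respect to $\log r$ turns the one measured wave into formal solutions of arbitrarily high order $M$.

Section \ref{sec_laplace} derives the Laplace transform identity for each of these solutions, together with the identities of the next two orders. The first identity forces the jumps of $V-\tilde V$ to occur in perpendicular pairs. As $M\to\infty$, the third contains an exponential sum whose coefficients are real except for one contribution from the logarithm. In Sections \ref{sec_const} and \ref{sec_an} we show that this contribution cannot be cancelled.

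The proofs use that the potentials are real, so absorbing media, which are allowed in \cite{BL}, are not covered. We do not know whether right angles can be allowed in Theorem \ref{thm3} for $n\ge3$, or whether admissibility can be dropped in Theorem \ref{thm2}. An example at the end of Section \ref{sec_const} shows that the local statement behind Theorem \ref{thm2} is false without it.

\section{Localization to an edge}\label{sec_edge}

The far field pattern enters the proofs only through the following proposition. From now on we write
\[
W=V-\lambda,\qquad\tilde W=\tilde V-\lambda,\qquad Q=V-\tilde V.
\]

\begin{prop}\label{prop_edge}
Let $V\ne\tilde V$ be polyhedral potentials with the same far field pattern. Then they have a common edge, with a neighbourhood $B\times Y$ where $B$ is a disc centred at $0$ and $Y$ is a ball, such that $Q\not\equiv0$ in $B\times Y$ and the following holds. There are a closed arc $\Gamma$ of length less than $\pi$ and real functions $u,\tilde u\in H^2(B\times Y)$ with
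\[
\Delta u=Wu,\quad\Delta\tilde u=\tilde W\tilde u,\qquad Q=0\ \text{ and }\ u=\tilde u\ \text{ for }\theta\notin\Gamma,
\]
and $u$ does not vanish to infinite order at any point.
\end{prop}

We use two standard facts. By Rellich's lemma, a radiating solution of the Helmholtz equation outside a ball is zero if its far field pattern is zero \cite{CK,H}. By strong unique continuation, an $H^2_{\rm loc}$ solution of $\Delta u=Wu$ with bounded $W$ in a connected open set is zero if it vanishes to infinite order at a point \cite{JK}. We also need some geometry.

\begin{lemma}\label{lem_geom}
Let $\Sigma\subset\mR^n$ be a nonempty finite union of compact convex polytopes of dimension $n$. There are a subspace $E$ of codimension two, a ball $O$ centred at a point $z\in E$, and a closed wedge $C$ with axis $E$ and angle less than $\pi$, such that
\[
E\cap O\subset\Sigma\cap O\subset C
\]
and $O\setminus C$ lies in the unbounded component of $\mR^n\setminus\Sigma$.
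\end{lemma}

\begin{proof}
Let $v$ be a vertex of the convex hull of $\Sigma$. If $n=2$, take $E=\{v\}$. If $n\ge3$, choose an affine function $\ell$ with $\ell(v)=0$ and $\ell>0$ on $\Sigma\setminus\{v\}$. For small $\delta>0$, the set $\Sigma$ coincides in $\{\ell<2\delta\}$ with a cone with vertex $v$. Its intersection with $H=\{\ell=\delta\}$ is a union of compact convex polytopes of dimension $n-1$. By induction we obtain $z,E',C'$ in $H$.

Let $E$ be the affine span of $E'$ and $v$, and let $C$ be the wedge with axis $E$ and section $C'$. The inclusions hold for a small ball $O$ about $z$. The set $O\setminus C$ is connected, misses $\Sigma$, and meets the unbounded component of $H\setminus\Sigma$. This proves the last assertion.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_edge}]
Choose one family of hyperplanes for both potentials. By analyticity, $\Sigma=\operatorname{supp}Q$ is a union of closed bounded cells of this family, so Lemma \ref{lem_geom} applies. Move $z$ slightly within $E$ so that every hyperplane of the family through $z$ contains $E$. Then $(z,E)$ is an edge of both potentials, and $z\in\Sigma$.

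By Rellich's lemma and unique continuation, the total waves agree in the unbounded component of $\mR^n\setminus\Sigma$, hence in $O\setminus C$. The total wave for $V$ is not identically zero, since an entire radiating solution of the Helmholtz equation vanishes. We take $u,\tilde u$ to be either the real parts or the imaginary parts of the two total waves, so that $u\not\equiv0$. Strong unique continuation gives the last claim.
\end{proof}

We shall repeatedly replace $Y$ by a smaller ball, not necessarily concentric. The conclusions of Proposition \ref{prop_edge} persist, because $Q$ is analytic in each wedge.

\section{Logarithmic expansions}\label{sec_log}

Taylor expansion in each wedge gives $W\sim\sum_{k\ge0}r^kW_k(\theta,y)$, where $W_k$ is piecewise a trigonometric polynomial in $\theta$. We use the same notation for $\tilde W$ and $Q$. Put
\[
P_m=(m+\partial_t)^2+\partial_\theta^2,
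\]
so that $\Delta_x\bigl(r^mF(\log r,\theta)\bigr)=r^{m-2}(P_mF)(\log r,\theta)$. A \emph{formal solution} for $W$ is a sequence $U=(U_m)_{m\ge0}$ of polynomials in $t$, with real coefficients in $C^\infty(Y;C^{1,1}(S^1))$, such that
\begin{equation}\label{formal}
P_mU_m=\sum_{k\ge0}W_kU_{m-2-k}-\Delta_yU_{m-2}.
\end{equation}
Terms with a negative index are zero. If $U$ is a formal solution, so is $\partial_tU$.

\begin{prop}\label{prop_tower}
In the situation of Proposition \ref{prop_edge}, assume that $W_0(\cdot,y)$ is nondegenerate for all $y\in Y$. After shrinking $Y$, there is $N\ge1$ with the following property. For each $M\in\mathcal M=\{N,N+2,\dots\}$ there are formal solutions $U^M$ for $W$ and $\tilde U^M$ for $\tilde W$ which agree for $\theta\notin\Gamma$. They satisfy $U^{M+2}=\partial_tU^M$, $\tilde U^{M+2}=\partial_t\tilde U^M$, $U^M_m=0$ for $m<M$, and
\[
U^M_M=h_M:=\re(a_Me^{iM\theta}),\qquad U^M_{M+1}=g_M:=\re(b_Me^{i(M+1)\theta}).
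\]
Here $a_M,b_M\in C^\infty(Y)$, and $a_M$ has no zeros. Moreover
\begin{align}
2(M+2)a_{M+2}&=\tau(a_M+\xi_M\bar a_M),\label{reca}\\
2(M+3)b_{M+2}&=\tau(b_M+\xi_{M+1}\bar b_M)\label{recb}\\
&\qquad+\tfrac1{2\pi}\bigl(\hat W_1(-3)a_M+\hat W_1(-2M-3)\bar a_M\bigr),\notag
\end{align}
where $\tau=\hat W_0(-2)/2\pi$ and $\xi_M=\hat W_0(-2M-2)/\hat W_0(-2)=O(1/M)$.
\end{prop}

We first study the operators $P_m$. For $m\ge1$ let $\mathcal H_m$ be the span of $\cos m\theta$ and $\sin m\theta$, and let $\Pi_m$ be the orthogonal projection onto $\mathcal H_m$.

\begin{lemma}\label{lem_P}
Let $m\ge1$ and let $F$ be a polynomial in $t$ with coefficients in $L^\infty(S^1)$. Then $P_mU=F$ has a polynomial solution with coefficients in $C^{1,1}(S^1)$, depending linearly and boundedly on $F$ of a given degree. If $F$ is independent of $t$, every polynomial solution satisfies $2m\,\partial_tU=\Pi_mF$. If $F=0$, then $U\in\mathcal H_m$.
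\end{lemma}

\begin{proof}
On polynomials with coefficients orthogonal to $\mathcal H_m$, the operator $P_m$ is the sum of the invertible operator $m^2+\partial_\theta^2$ and a commuting operator that lowers the degree in $t$. Hence it is invertible there. On polynomials with coefficients in $\mathcal H_m$ it equals $(2m+\partial_t)\partial_t$, where the first factor is invertible and the second is onto. All claims follow.
\end{proof}

\begin{lemma}\label{lem_exp}
Let $u\in H^2(B\times Y)$ be a real solution of $\Delta u=Wu$. There is a formal solution $U$, with $U_0$ depending only on $y$, such that on a slightly smaller neighbourhood
\begin{equation}\label{exp}
\partial_y^\beta\Bigl(u-\sum_{m\le K}r^mU_m(\log r,\theta,y)\Bigr)=O(r^{K+1/2})
\end{equation}
for all multi-indices $\beta$ and all odd $K\ge-1$.
\end{lemma}

\begin{proof}
All $y$-derivatives of $W$ are bounded. Interior $L^p$ estimates and difference quotients in $y$ show that every $\partial_y^\beta u$ has second derivatives in $L^p_{\rm loc}$ for all $p<\infty$. After shrinking the neighbourhood once, these functions are therefore bounded and $C^1$. This gives \eqref{exp} for $K=-1$.

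Assume \eqref{exp} for some $K$. The right hand sides of \eqref{formal} are then defined for $m\le K+2$. Let $U_m'$, $2\le m\le K+2$, be corresponding solutions from Lemma \ref{lem_P}, and set $v=u-\sum r^mU_m'$. Each $r^mU_m'$ is $C^1$ across $r=0$. Thus $\Delta_xv=f$ in $B$ in the sense of distributions, where $\partial_y^\beta f=O(r^{K+1/2})$ for all $\beta$. Identify $\mR^2$ with $\mC$ and put
\[
v_0(x,y)=\frac1{2\pi}\int_B\Bigl(\log\Bigl|1-\frac x{x'}\Bigr|+\re\sum_{m=1}^{K+2}\frac1m\Bigl(\frac x{x'}\Bigr)^m\Bigr)f(x',y)\,dx'.
\]
Then $\Delta_xv_0=f$. For $|x|=1$ the kernel is $O(|x'|^{-K-2})$ near $0$ and $O(|x'|^{-K-3})$ at infinity, so it is integrable against $|x'|^{K+1/2}$ over $\mR^2$. Scaling gives $\partial_y^\beta v_0=O(r^{K+5/2})$.

The function $v-v_0$ is harmonic in $x$ and bounded together with its $y$-derivatives. Adding its Taylor polynomial of degree $K+2$ to $\sum r^mU_m'$ gives \eqref{exp} for $K+2$, with coefficients that satisfy \eqref{formal}. The coefficients of an expansion in the functions $r^m(\log r)^j$ are unique, so those with $m\le K$ have not changed.
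\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_tower}]
Let $U,\tilde U$ be the formal solutions given by Lemma \ref{lem_exp} for $u,\tilde u$. They agree for $\theta\notin\Gamma$, and so do all their $t$-derivatives. We have $U\ne0$ since $u$ does not vanish to infinite order. If $U_0\ne0$, then $\partial_tU_0=\partial_tU_1=0$ and $4\partial_tU_2=U_0\,\Pi_2W_0\ne0$ by Lemma \ref{lem_P}. In this case we replace $U,\tilde U$ by $\partial_tU,\partial_t\tilde U$. Now the first nonzero term $U_N$ has index $N\ge1$. Define
\[
U^{N+2j}=\partial_t^jU,\qquad\tilde U^{N+2j}=\partial_t^j\tilde U.
\]

Suppose that $U^M_m=0$ for $m<M$. By \eqref{formal} and Lemma \ref{lem_P}, the next two terms $h_M\in\mathcal H_M$ and $g_M\in\mathcal H_{M+1}$ are independent of $t$. Hence $U^{M+2}_m=0$ for $m<M+2$, and the same lemma gives
\begin{align*}
2(M+2)h_{M+2}&=\Pi_{M+2}(W_0h_M),\\
2(M+3)g_{M+2}&=\Pi_{M+3}(W_0g_M+W_1h_M).
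\end{align*}
The terms $\Delta_yh_M$ and $\Delta_yg_M$ are annihilated by the projections. These two identities are \eqref{reca} and \eqref{recb}. Shrink $Y$ so that $a_N$ has no zeros. Nondegeneracy says that $\tau\ne0$ and $|\xi_M|\ne1$, so by \eqref{reca} no $a_M$ has a zero.
\end{proof}

\section{Laplace transform identities}\label{sec_laplace}

We keep the assumptions of Proposition \ref{prop_tower}. Let $d$ be the least index with $Q_d\not\equiv0$, and write $q_k=Q_{d+k}$. Shrink $Y$ so that $q_0(\cdot,y)\ne0$ for all $y\in Y$. We identify $\Gamma$ with an interval $[p,p']$, and for $M\in\mathcal M$ we put
\[
\mu=M+2,\qquad\nu=M+d+4,\qquad\sigma=2M+d+4.
\]
Thus $\sigma$ runs through an arithmetic progression with difference $4$.

\begin{prop}\label{prop_id}
For all $M\in\mathcal M$ and $y\in Y$,
\begin{gather}
\hat q_0(d+2)=\hat q_0(\sigma-2)=0,\label{id1}\\
b_M\hat q_0(\sigma)+a_M\hat q_1(\sigma-1)+\bar a_M\hat q_1(d+3)=0,\label{id2}
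\end{gather}
and
\begin{multline}\label{id3}
T_M+I_M+J_M+b_M\hat q_1(\sigma+1)+\bar b_M\hat q_1(d+3)\\
+a_M\hat q_2(\sigma)+\bar a_M\hat q_2(d+4)=0,
\end{multline}
where
\begin{align*}
T_M&=2ia_{M+2}\int_\Gamma\theta\,q_0\,e^{i(\sigma+2)\theta}\,d\theta,\\
I_M&=2\int_\Gamma(q_0\phi_M+\tilde W_0w_M)e^{i\nu\theta}\,d\theta,\\
J_M&=\int_\Gamma\Bigl(\frac{\Delta_y(q_0h_M)}{2(\nu-1)}-\frac{q_0\Delta_yh_M}{2(M+1)}\Bigr)e^{i\nu\theta}\,d\theta.
\end{align*}
Here $\phi_M$ is any real solution of $\phi''+\mu^2\phi=W_0h_M$ on $\Gamma$, and $w_M$ is the solution of $w''+(\nu-2)^2w=q_0h_M$ on $S^1$ that vanishes outside $\Gamma$.
\end{prop}

\begin{proof}
The difference $Z=U^M-\tilde U^M$ vanishes for $\theta\notin\Gamma$ and satisfies
\begin{equation}\label{Z}
P_mZ_m=\sum_k\tilde W_kZ_{m-2-k}-\Delta_yZ_{m-2}+\sum_kq_kU^M_{m-2-d-k}.
\end{equation}
A polynomial solution of $P_mF=0$ that vanishes on an arc is zero, as one sees from its top coefficient in $t$. Hence $Z_m=0$ for $m<\nu-2$, and $Z_{\nu-2}$ and $Z_{\nu-1}$ are independent of $t$. In particular $w_M$ exists and equals $Z_{\nu-2}$.

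Integrating \eqref{Z} with $m=\nu-2$ against $2e^{im\theta}$ gives
\begin{equation}\label{laplace}
2\int_\Gamma q_0h_Me^{i(M+d+2)\theta}\,d\theta=a_M\hat q_0(\sigma-2)+\bar a_M\hat q_0(d+2)=0.
\end{equation}
Thus $|\hat q_0(d+2)|=|\hat q_0(\sigma-2)|$ for all $M\in\mathcal M$. The right hand side tends to zero, which proves \eqref{id1}. The same integration with $m=\nu-1$ gives \eqref{id2}.

For $m=\nu$ we have $Z_\nu=tw_{M+2}+\psi$ and $U^M_{M+2}=th_{M+2}+\phi$, with $\psi,\phi$ independent of $t$. At $t=0$, equation \eqref{Z} reads
\begin{equation}\label{third}
\psi''+\nu^2\psi=q_0\phi-2\nu w_{M+2}+\tilde W_0w_M-\Delta_yw_M+q_1g_M+q_2h_M.
\end{equation}
We integrate this against $2e^{i\nu\theta}$. The left hand side gives zero, and the last two terms give the last four terms of \eqref{id3}.

By \eqref{formal}, $\phi''+\mu^2\phi=W_0h_M-2\mu h_{M+2}-\Delta_yh_M$. Therefore, on $\Gamma$,
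\[
\phi=\phi_M-\theta\im(a_{M+2}e^{i\mu\theta})-\frac{\Delta_yh_M}{4(M+1)}\pmod{\mathcal H_\mu}.
\]
Elements of $\mathcal H_\mu$ do not contribute to the integral, since \eqref{id1} for $M+2$ gives $\hat q_0(\sigma+2)=\hat q_0(d+2)=0$. The middle term contributes
\[
i\int_\Gamma\theta q_0\bigl(a_{M+2}e^{i(\sigma+2)\theta}-\bar a_{M+2}e^{i(d+2)\theta}\bigr)\,d\theta.
\]
Next, $(\partial_\theta^2+\nu^2)(\theta e^{i\nu\theta})=2i\nu e^{i\nu\theta}$, and $w_{M+2}$ has zero Cauchy data at the ends of $\Gamma$. Integration by parts gives
\[
-4\nu\int_\Gamma w_{M+2}e^{i\nu\theta}d\theta
=i\int_\Gamma\theta q_0\bigl(a_{M+2}e^{i(\sigma+2)\theta}+\bar a_{M+2}e^{i(d+2)\theta}\bigr)\,d\theta.
\]
These two contributions add up to $T_M$. Finally,
\begin{equation}\label{wint}
\int_\Gamma w_Me^{i\nu\theta}\,d\theta=-\frac1{4(\nu-1)}\int_\Gamma q_0h_Me^{i\nu\theta}\,d\theta,
\end{equation}
so the remaining terms give $I_M+J_M$.
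\end{proof}

In polar coordinates, \eqref{laplace} says that the Laplace transform of $r^{d+M}q_0h_M$ over the sector $\theta\in\Gamma$ vanishes at the vectors $\rho\in\mC^2$ with $\rho\cdot\rho=0$ for which it converges. This is the identity used in \cite[Section 5]{PSV}, now available for infinitely many degrees.

We next fix $y$ and let $M\to\infty$. If $F$ is piecewise smooth and $[F]_\vt$ denotes its jump at $\vt$, integration by parts gives
\begin{equation}\label{parts}
\hat F(m)\sim\sum_{k\ge0}\Bigl(\frac im\Bigr)^{k+1}\sum_\vt[F^{(k)}]_\vt\,e^{im\vt}.
\end{equation}
Let $\Gamma_0=[p,p+\pi/2)$. Each point of $\Gamma$ has the form $\vt$ or $\vt+\pi/2$ with $\vt\in\Gamma_0$. The numbers $e^{4i\vt}$, $\vt\in\Gamma_0$, are distinct. A Vandermonde determinant therefore shows that, for finite sums with constant coefficients,
\begin{equation}\label{vander}
\sum_{\vt\in\Gamma_0}C_\vt e^{i\sigma\vt}\to0\ \text{ as }M\to\infty\quad\Longrightarrow\quad\text{all }C_\vt=0.
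\end{equation}
We say that such a sum is of \emph{real type} if all $C_\vt$ are real.

\begin{lemma}\label{lem_pair}
The number $\eps=i^\sigma$, which does not depend on $M$, is $1$ or $-1$, and
\[
[q_0^{(k)}]_\vt=\eps\,[q_0^{(k)}]_{\vt+\pi/2},\qquad\vt\in\Gamma_0,\ k\ge0.
\]
Let $l$ be the least integer for which $q_0^{(l)}$ has a jump, and put $\kappa_\vt=[q_0^{(l)}]_\vt$. Then
\begin{equation}\label{T}
\frac{T_M}{a_M}=-\pi\tau\Bigl(\frac i\sigma\Bigr)^{l+2}\sum_{\vt\in\Gamma_0}\kappa_\vt e^{2i\vt}e^{i\sigma\vt}+O(\sigma^{-l-3}).
\end{equation}
\end{lemma}

\begin{proof}
Apply \eqref{parts} to $\hat q_0(\sigma-2)=0$. The $k$th inner sum is
\[
\sum_{\vt\in\Gamma_0}\bigl([q_0^{(k)}]_\vt-\eps[q_0^{(k)}]_{\vt+\pi/2}\bigr)e^{i(\sigma-2)\vt}.
\]
By \eqref{vander} and induction on $k$, all its coefficients vanish. The function $q_0$ is nonzero, piecewise analytic and zero on an arc, so one of its derivatives has a jump. The jumps are real, and hence so is $\eps$.

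In the leading term of \eqref{parts} for $F=\theta q_0$ and $m=\sigma+2$, the pair $\vt,\vt+\pi/2$ contributes $\bigl(\vt-(\vt+\pi/2)\bigr)\kappa_\vt e^{i(\sigma+2)\vt}$. Since $a_{M+2}/a_M=\tau/\sigma+O(\sigma^{-2})$ by \eqref{reca}, we obtain \eqref{T}.
\end{proof}

Since $\eps$ is real, all inner sums in \eqref{parts} are of real type when $m=\sigma$ and $F$ is real and supported in $\Gamma$. The factor $e^{2i\vt}$ in \eqref{T} breaks this pattern, and the next lemma exploits this.

\begin{lemma}\label{lem_S}
Let $d=0$ and suppose that $\tau$ is real.
\begin{enumerate}
\item[(a)] The step function $q_0$ has at least two jumps in $\Gamma_0$.
\item[(b)] We have
\[
\sigma^2(T_M+I_M)=a_MS(\sigma)+\beta\bar a_M+O(|a_M|/\sigma),
\]
where the constant $\beta$ and the sum $S$ depend only on $W_0(\cdot,y)$, $\tilde W_0(\cdot,y)$ and $\Gamma$, and
\begin{equation}\label{S}
S(\sigma)=\pi\tau\sum_{\vt\in\Gamma_0}\kappa_\vt e^{2i\vt}e^{i\sigma\vt}+(\text{a sum of real type}).
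\end{equation}
\item[(c)] No sum of the form \eqref{S} satisfies $S(\sigma+4)-S(\sigma)\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Otherwise, by Lemma \ref{lem_pair}, $q_0$ is a nonzero multiple of the characteristic function of an arc of length $\pi/2$. Then $\hat q_0(2)\ne0$, contrary to \eqref{id1}.

(b) Here $l=0$, and \eqref{T} gives the first sum in \eqref{S}. To compute $I_M$, choose $\phi_M$ with zero Cauchy data at $p$. Both $\phi_M$ and $w_M$ are then given by the kernel $\mu^{-1}\sin\mu(\theta-s)$, and $\mu=\sigma/2$. Put
\begin{align*}
K(\theta,s)&=q_0(\theta)W_0(s)+\tilde W_0(\theta)q_0(s)\\
&=W_0(\theta)W_0(s)-\tilde W_0(\theta)\tilde W_0(s).
\end{align*}
With double integrals taken over $p<s<\theta<p'$, we get
\begin{multline*}
i\sigma I_M=\iint K(\theta,s)\bigl(a_Me^{i(\sigma+2)\theta-2is}+\bar a_Me^{i(\sigma+2)\theta-i(\sigma-2)s}\\
-a_Me^{2i\theta+i(\sigma-2)s}-\bar a_Me^{2i\theta+2is}\bigr)\,ds\,d\theta.
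\end{multline*}
By the first formula for $K$ and \eqref{id1}, each of the last two terms has integral zero over the whole square $\Gamma\times\Gamma$. By the second formula, $K$ is symmetric. Hence the fourth term may be dropped, and the third may be replaced by $+a_Me^{i(\sigma-2)\theta+2is}$. It follows that
\[
i\sigma I_M=a_M\hat G(\sigma)+\bar a_M\iint K(\theta,s)e^{i(\sigma+2)\theta-i(\sigma-2)s}\,ds\,d\theta,
\]
where
\[
G(\theta)=2\chi_\Gamma(\theta)\int_p^\theta K(\theta,s)\cos2(\theta-s)\,ds.
\]
The function $G$ is real and piecewise smooth, so $\hat G(\sigma)$ is $i/\sigma$ times a sum of real type, up to $O(\sigma^{-2})$. In the remaining double integral we integrate first in $s$. The endpoint $s=\theta$ gives $i\beta/(\sigma-2)$ with $\beta=\int_\Gamma K(\theta,\theta)e^{4i\theta}d\theta$. The terms from $s=p$ and from the jumps still oscillate in $\theta$, and they are $O(\sigma^{-2})$. This proves (b).

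(c) The interval $\Gamma_0$ contains only one multiple of $\pi/2$. By (a) there is $\vt\in\Gamma_0$ with $\kappa_\vt\sin2\vt\ne0$. The coefficient $C_\vt$ of $S$ has imaginary part $\pi\tau\kappa_\vt\sin2\vt\ne0$, and $e^{4i\vt}\ne1$. Thus $S(\sigma+4)-S(\sigma)$ has the nonzero coefficient $(e^{4i\vt}-1)C_\vt$, and \eqref{vander} applies.
\end{proof}

\section{The piecewise constant case}\label{sec_const}

We now prove Theorems \ref{thm1} and \ref{thm2}. The first step is to verify the claims about admissibility. The case of one arc below is the invertibility of \eqref{psv}, due to \cite{PSV}.

\begin{lemma}\label{lem_adm}
\begin{enumerate}
\item[(a)] The characteristic function of an arc of length $L\in(0,\pi)$ is nondegenerate.
\item[(b)] A real step function whose jumps lie on two lines through the origin is balanced or nondegenerate.
\item[(c)] If $D_1,\dots,D_k$ are convex polyhedra, then $\sum c_j\chi_{D_j}$ is admissible for almost every $c\in\mR^k$.
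\end{enumerate}
\end{lemma}

\begin{proof}
(a) Here $|\hat f(2m)|=|\sin mL|/m$. The addition formula and induction give $|\sin mL|<m\sin L$ for $m\ge2$.

(b) Such a function is a linear combination of $1$ and the characteristic functions of two half circles and of their intersection. The first three are balanced and do not affect $\hat f(2m)$ for $m\ge1$. Now use (a).

(c) Moving $z$ slightly within $E$ does not change the profile. So each profile has the form $f=\sum c_j\chi_{A_j}$, where $A_j$ is the profile set of $D_j$ and is empty, the whole circle, or an arc of length at most $\pi$. If no $A_j$ has length in $(0,\pi)$, then $f$ is balanced. Otherwise $E$ contains an $(n-2)$-dimensional face of some $D_j$, which leaves finitely many patterns $(A_1,\dots,A_k)$. For each of them, the quadratic forms $|\hat f(2)|^2$ and $|\hat f(2)|^2-|\hat f(2m)|^2$ in $c$ are nonzero at a coordinate vector, by (a). Their zero sets have measure zero.
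\end{proof}

At an edge of a polyhedron, the Lipschitz boundary consists of at most two half-hyperplanes. So Theorem \ref{thm1} follows from (b) and Theorem \ref{thm2}.

\begin{proof}[Proof of Theorem \ref{thm2}]
Suppose that $V\ne\tilde V$ and apply Proposition \ref{prop_edge}. Now $W,\tilde W,Q$ depend only on $\theta$. If both profiles were balanced, $Q(\theta)+Q(\theta+\pi)$ would be constant. Since $Q$ is supported in an arc shorter than $\pi$, this would force $Q=0$. Exchanging the potentials if necessary, we may assume that $W_0$ is nondegenerate. After a rotation in $x$, the constant $\tau$ is real.

We have $d=0$, $q_1=q_2=0$ and
\[
J_M=-\frac{\hat q_0(\sigma)\Delta_ya_M+\hat q_0(4)\Delta_y\bar a_M}{2(M+1)(M+3)}.
\]
By \eqref{reca}, $a_M$ is a nonzero real constant multiple of $\alpha_M$, where
\begin{equation}\label{alpha}
\alpha_N=a_N,\qquad\alpha_{M+2}=\alpha_M+\xi_M\bar\alpha_M.
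\end{equation}
Thus \eqref{id3} and Lemma \ref{lem_S}(b) give
\begin{equation}\label{const}
\alpha_MS(\sigma)+\beta\bar\alpha_M-2\hat q_0(4)\Delta_y\bar\alpha_M=O\Bigl(\frac{|\alpha_M|+|\Delta_y\alpha_M|}M\Bigr),
\end{equation}
with $S$ and $\beta$ independent of $y$.

Choose $y_1,y_2\in Y$, possibly equal, such that $\alpha_N(y_1),\alpha_N(y_2)$ span over $\mR$ the same subspace of $\mC$ as all the values of $\alpha_N$. This subspace also contains the values of $\Delta_y\alpha_N$. The recursion \eqref{alpha} is $\mR$-linear and independent of $y$. Hence, with $A_M=\max_k|\alpha_M(y_k)|>0$, we have $|\Delta_y\alpha_M(y_k)|\le CA_M$ for a constant $C$ independent of $M$. Since $\xi_M=O(1/M)$, both $\alpha_M(y_k)$ and $\Delta_y\alpha_M(y_k)$ change by $O(A_M/M)$ when $M$ is replaced by $M+2$.

Subtracting \eqref{const} for $M$ from \eqref{const} for $M+2$, we obtain
\[
\alpha_M(y_k)\bigl(S(\sigma+4)-S(\sigma)\bigr)=O(A_M/M),\qquad k=1,2.
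\]
Therefore $S(\sigma+4)-S(\sigma)\to0$, which contradicts Lemma \ref{lem_S}(c).
\end{proof}

\begin{remark}
Without a condition on the profiles, the local situation of Proposition \ref{prop_edge} can occur. In the convex sector $\{x_1+2x_2>0,\ 2x_1+x_2>0\}$ let
\[
u=\begin{cases}\cosh x_1\cosh x_2+2\sinh x_1\sinh x_2,&x_1,x_2\ge0,\\ \cosh(x_1+2x_2),&x_2<0,\\ \cosh(2x_1+x_2),&x_1<0,\end{cases}
\]
and let $u=1$ outside it. Then $u\in C^{1,1}_{\rm loc}(\mR^2)$ and $\Delta u=Wu$, where $W$ equals $2,5,5,0$ in the four regions. Outside the sector, $u$ agrees with the solution $\tilde u=1$ for $\tilde W=0$.
\end{remark}

\section{The piecewise analytic case}\label{sec_an}

It remains to prove Theorem \ref{thm3}. Suppose that $V\ne\tilde V$ and apply Proposition \ref{prop_edge}.

At least one of the two potentials has $L<\pi$ at the edge. Indeed, suppose that each is analytic on both sides of a hyperplane containing $E$. One half of the hyperplane of $V$ lies in the region $\theta\notin\Gamma$. If the hyperplanes are different, $V=\tilde V$ is analytic across that half, so the two analytic pieces of $V$ coincide. We may thus take the two hyperplanes to be equal. Both sides of this hyperplane meet the region $\theta\notin\Gamma$, and we get the contradiction $Q\equiv0$.

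We may therefore assume, after rotating and shrinking $Y$, that
\[
W_0=c_0(y)+c(y)\chi_{(-L/2,L/2)}(\theta),\qquad0<L<\pi,\quad c(y)\ne0.
\]
By Lemma \ref{lem_adm}(a), Sections \ref{sec_log} and \ref{sec_laplace} apply. Now $\tau=c\sin L/2\pi$ is real, and $\xi_M$ is the number in \eqref{psv}. With $\alpha_M$ as in \eqref{alpha}, we have
\begin{equation}\label{aM}
a_M=\rho_M\,c(y)^j\alpha_M(y),\qquad j=(M-N)/2,
\end{equation}
for real constants $\rho_M\ne0$.

The recursion \eqref{alpha} multiplies the real and imaginary parts of $\alpha_M$ by $1+\xi_M$ and $1-\xi_M$. The series $\sum_{M\in\mathcal M}\xi_M$ converges by Dirichlet's test, $\sum\xi_M^2<\infty$, and $|\xi_M|<1$. So both products $\prod(1\pm\xi_M)$ have nonzero limits. It follows that $\alpha_M$ and its $y$-derivatives converge, and the limit of $\alpha_M$ is nonzero.

All estimates below are at one fixed $y$. Put
\[
\omega_M=\bar a_M/a_M,\qquad\eta_M=b_M/a_M.
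\]
Then $\omega_M$ converges to a number of modulus one, and \eqref{reca} and \eqref{recb} give
\begin{equation}\label{eta}
\eta_{M+2}=\eta_M+\frac{\hat W_1(-3)}{2\pi\tau}+O\Bigl(\frac{1+|\eta_M|}M\Bigr).
\end{equation}

\subsection{Different profiles}

Suppose first that $d=0$. The function $q_0$ can jump only at the two rays of $V$ and the two rays of $\tilde V$. By Lemmas \ref{lem_pair} and \ref{lem_S}(a), these four rays are distinct and lie at $\vt_1,\vt_2,\vt_1+\pi/2,\vt_2+\pi/2$ with $\vt_1,\vt_2\in\Gamma_0$. The jumps are nonzero and have the form $\kappa_1,\kappa_2,\eps\kappa_1,\eps\kappa_2$. The equation $\hat q_0(2)=0$ reads
\[
(1-\eps)(\kappa_1e^{2i\vt_1}+\kappa_2e^{2i\vt_2})=0.
\]
The two exponentials are independent over $\mR$, so $\eps=1$. The jumps add up to zero, so $\kappa_2=-\kappa_1$. Since the jump at $-L/2$ is $c(y)$, and this reasoning is valid for every $y$, we have $q_0=c(y)q_*(\theta)$ with $q_*$ independent of $y$. Also
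\[
\hat q_0(\sigma)=\frac{2i\kappa_1}\sigma\Lambda(\sigma),\qquad\Lambda(\sigma)=e^{i\sigma\vt_1}-e^{i\sigma\vt_2},
\]
and $|\Lambda(\sigma)|+|\Lambda(\sigma+4)|$ is bounded away from zero.

We first determine the behaviour of $\eta_M$. Identity \eqref{id2} says that
\begin{equation}\label{id2b}
\eta_M\hat q_0(\sigma)+\hat q_1(\sigma-1)+\omega_M\hat q_1(3)=0.
\end{equation}
This gives $\eta_M=O(M)$ for at least one of any two consecutive $M\in\mathcal M$, and then for all $M$ by \eqref{eta}. So $x_M=2i\kappa_1\eta_M/\sigma$ satisfies $x_{M+2}-x_M\to0$, and $x_M\Lambda(\sigma)$ converges to a number of modulus $|\hat q_1(3)|$. If this number were nonzero, $x_M$ would stay away from zero and $\Lambda(\sigma+4)-\Lambda(\sigma)\to0$. This is impossible by \eqref{vander}, as at most one of the numbers $e^{4i\vt_k}$ equals $1$. Thus $\hat q_1(3)=0$.

Now \eqref{id2b} and \eqref{eta} give $\eta_M=O(1)$ in the same way. The constant term in \eqref{eta} must then vanish, so $\eta_{M+2}-\eta_M=O(1/M)$. Let $z_k$ be the sum of the jumps of $e^{-i\theta}q_1$ at $\vt_k$ and $\vt_k+\pi/2$. By \eqref{parts} and \eqref{id2b},
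\[
\sum_{k=1,2}(2\kappa_k\eta_M+z_k)e^{i\sigma\vt_k}=O(1/M).
\]
Using this for $M$ and $M+2$, we find $2\kappa_k\eta_M+z_k=O(1/M)$ for $k=1,2$. Hence $\eta_M=\eta+O(1/M)$ for a constant $\eta$ with $z_k=-2\kappa_k\eta$. The corresponding sums of jumps of $e^{i\theta}q_1$ are $\bar z_k$, so
\[
\hat q_1(\sigma+1)=-\bar\eta\,\hat q_0(\sigma)+O(\sigma^{-2}).
\]
Together with \eqref{id2b}, this yields
\begin{equation}\label{q1}
\begin{split}
\eta_M\hat q_1(\sigma+1)&=\eta\hat q_1(\sigma+1)-\bar\eta(\eta_M-\eta)\hat q_0(\sigma)+O(\sigma^{-3})\\
&=\eta\hat q_1(\sigma+1)+\bar\eta\hat q_1(\sigma-1)+|\eta|^2\hat q_0(\sigma)+O(\sigma^{-3}).
\end{split}
\end{equation}

We turn to $J_M$. It equals $\hat q_*(\sigma)e_M+\hat q_*(4)\bar e_M$, where
\[
e_M=\frac{\Delta_y(ca_M)}{4(M+3)}-\frac{c\,\Delta_ya_M}{4(M+1)}.
\]
With $\gamma=\nabla c/c$, formula \eqref{aM} gives
\[
\frac{e_M}{\rho_Mc^{j+1}}=\delta_0\Delta_y\alpha_M+\delta_1(2\gamma\cdot\nabla\alpha_M+\alpha_M\operatorname{div}\gamma)+\delta_2|\gamma|^2\alpha_M,
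\]
where
\[
\delta_k=\frac{(j+1)^k}{4(M+3)}-\frac{j^k}{4(M+1)}.
\]
Each of $\delta_0$, $\delta_1$ and $\delta_2-\frac18$ is a constant multiple of $((M+1)(M+3))^{-1}$. By the convergence of $\alpha_M$ and its derivatives, $\sigma^2(e_M/a_M-c|\gamma|^2/8)$ converges. Consequently
\begin{equation}\label{J}
\frac{J_M}{a_M}=\frac{|\gamma|^2}8\bigl(\hat q_0(\sigma)+\omega_M\hat q_0(4)\bigr)+\frac{\text{const}+o(1)}{\sigma^2}.
\end{equation}

Divide \eqref{id3} by $a_M$, and insert \eqref{q1}, \eqref{J} and Lemma \ref{lem_S}(b). For some constants $\beta_0,\beta_1$, the result is
\[
\hat F(\sigma)+\beta_0\omega_M+\sigma^{-2}\bigl(S(\sigma)+\beta_1+o(1)\bigr)=0,
\]
where
\[
F=q_2+2\re(\eta e^{i\theta})q_1+\bigl(|\eta|^2+|\gamma|^2/8\bigr)q_0.
\]
This function is real, so $\hat F(\sigma)=i\sigma^{-1}S_1(\sigma)-\sigma^{-2}S_2(\sigma)+O(\sigma^{-3})$ with $S_1,S_2$ of real type. Letting $M\to\infty$, we get first $\beta_0=0$, then $S_1=0$ by \eqref{vander}, and finally $S(\sigma)-S_2(\sigma)\to-\beta_1$. As $S-S_2$ has the form \eqref{S}, this contradicts Lemma \ref{lem_S}(c).

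\subsection{Equal profiles}

Suppose now that $d>0$. Then $\tilde V$ has the same two rays as $V$, and $Q$ vanishes in the larger wedge by analyticity. The derivatives of $q_0$ can jump only at $\pm L/2$, so Lemma \ref{lem_pair} forces $L=\pi/2$. This finishes the proof for $n\ge3$.

Let $n=2$ and $L=\pi/2$. By unique continuation $u=\tilde u$ in the whole larger wedge, so we may take $\Gamma=[-\pi/4,\pi/4]$. We have $J_M=0$, and on $\Gamma$ both $W_0$ and $\tilde W_0$ equal a real constant $c_*$. Taking $\phi_M=c_*h_M/(4(M+1))$ and using \eqref{wint}, we get
\[
\frac{I_M}{a_M}=R\,\bigl(\hat q_0(\sigma)+\omega_M\hat q_0(d+4)\bigr),\qquad R=\frac{c_*(d+2)}{\sigma^2-(d+2)^2}.
\]

Put $X=i/\sigma$ and $\zeta_M=e^{-i\pi\sigma/4}$, so that $\zeta_{M+2}=-\zeta_M$. On $\Gamma$ the functions $q_k$ are trigonometric polynomials, and so \eqref{parts} is a convergent expansion for large $m$. Applying it with $m=\sigma$ to $q_0$, $e^{\pm i\theta}q_1$ and $q_2$ gives
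\[
\hat q_0(\sigma)=\zeta_MR_0,\qquad\hat q_1(\sigma\pm1)=\zeta_MR_\pm,\qquad\hat q_2(\sigma)=\zeta_MR_2,
\]
where $R_0,R_\pm,R_2$ are convergent power series in $X$ without constant term. The series $R,R_0,R_2$ have real coefficients. So does $R_+R_-$, since $R_+$ and $R_-$ have conjugate coefficients. By Lemma \ref{lem_pair}, the leading term of $R_0$ is $2\kappa X^{l+1}$, where $\kappa=\kappa_{-\pi/4}\ne0$.

Identity \eqref{id2} becomes
\[
\eta_M=-\frac{R_-+\zeta_M^{-1}\omega_M\hat q_1(d+3)}{R_0}.
\]
If $\hat q_1(d+3)\ne0$, then $|\eta_M|\to\infty$ and $\eta_{M+2}/\eta_M\to-1$, contrary to \eqref{eta}. Hence $\hat q_1(d+3)=0$ and $\eta_M=-R_-/R_0$. By \eqref{T}, identity \eqref{id3} now reads
\[
\zeta_M\bigl(A+O(|X|^{l+3})\bigr)+\omega_MA'=0,
\]
where
\[
A=R_2-\frac{R_+R_-}{R_0}+RR_0+i\pi\tau\kappa X^{l+2},\qquad A'=\hat q_2(d+4)+R\,\hat q_0(d+4).
\]
The coefficient of $X^{l+2}$ in the Laurent series $A$ is not real, and in particular it is not zero. Thus the error term is $o(|A|)$, and
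\[
\zeta_M(1+o(1))=-\omega_MA'/A.
\]
The function $A'/A$ is meromorphic at $X=0$ and bounded along our sequence, so the right hand side converges. But $\zeta_M$ has modulus one and alternates in sign. This contradiction completes the proof of Theorem \ref{thm3}. \qed

\end{document}
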